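# Serre splitting and K₁-stability for multigraded rings and monoid algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a Noetherian ring of dimension $d$ and $M$ any commutative monoid. We prove that every projective $R[M]$-module of rank greater than $\max(1,d)$ splits off a free summand and is cancellative. This proves the $K_0$-part of Gubeladze's 1999 stabilization conjecture. We also prove injective stability for $K_1$ and surjective stability for $K_2$ from $\max(3,d+2)$ on. These results follow from a theorem on arbitrary multigraded rings, in which Krull dimension is replaced by an invariant that disregards the dimension of the torus orbits.

## 1. Results

Rings are commutative. Projective modules are finitely generated and of constant rank. Throughout, $R$ is a Noetherian ring of finite dimension.

A *graded $R$-algebra* is an $R$-algebra graded by a torsion-free abelian group, with $R$ in degree $0$. Its minimal primes are homogeneous. For a graded domain $A$, let $R_A$ be the image of $R$ and $F(A)$ the field of homogeneous fractions of degree $0$. Put
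$$t(A)=\operatorname{trdeg}_{R_A}F(A),\qquad \delta(A)=\max(1,\dim R_A)+t(A).$$
In general, $\delta(A)$ is the supremum of $\delta(A/\mathfrak q)$ over the minimal primes $\mathfrak q$.

We write $\mathrm{Um}(P)$ for the set of unimodular elements of $P$. The group $E(A\oplus P)$ is generated by the maps $(a,p)\mapsto(a,p+aq)$ and $(a,p)\mapsto(a+\psi(p),p)$, with $q\in P$ and $\psi\in P^*$. Finally, $K_2(N,A)$ is the kernel of $\phi:\mathrm{St}_N(A)\to E_N(A)$.

**Theorem A.** *Let $\delta\ge1$ be an integer, $A$ a graded $R$-algebra with $\delta(A)\le\delta$, and $I$ a homogeneous ideal. Let $P$ be a projective $A$-module, not necessarily graded, of rank greater than $\delta$.*

1. *The map $\mathrm{Um}(P)\to\mathrm{Um}(P/IP)$ is surjective. In particular, $P\cong Q\oplus A$ for some $Q$.*
2. *$E(A\oplus P)$ is transitive on $\mathrm{Um}(A\oplus P)$, and $P$ is cancellative.*
3. *$GL_N(A)/E_N(A)\to K_1(A)$ is surjective for $N\ge\delta+1$ and bijective for $N\ge\delta+2$.*
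4. *$K_2(N,A)\to K_2(A)$ is surjective for $N\ge\delta+2$.*

**Theorem B.** *For every commutative monoid $M$, statements (1)–(4) hold for $A=R[M]$ with $\delta=\max(1,\dim R)$. Here $I$ is any ideal generated by elements $rm$ with $r\in R$, $m\in M$.*

Theorem A also covers the following rings.

* Every $\mathbb Z^r$-graded $R$-subalgebra of $R[x_1^{\pm1},\dots,x_r^{\pm1}]$ has $\delta(A)\le\max(1,\dim R)$. This includes ordinary, extended and symbolic multi-Rees algebras and their polynomial extensions.
* The coordinate ring of an affine variety over a field $k$, with a split torus action of complexity $c$, has $\delta(A)=c+1$. If it has an invariant $f$ transcendental over $k$, then taking $R=k[f]$ gives $\delta(A)=c$.

The splitting bound is sharp. For $A=R$ of positive dimension it is Serre's bound. The term $\max(1,\cdot)$ is needed because $\operatorname{Pic}k[x^2,x^3]\neq0$.

### Previous results

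For Laurent polynomial rings, splitting, cancellation and $K_1$-stability are in [BLR, Li, Su]. Projective modules over $R[M]$ with $R$ Dedekind were treated by Gubeladze and Swan [G1, S2].

For cancellative torsion-free $M$, Gubeladze conjectured stabilization bounds independent of $M$ [G3, Conjecture 2.4]. The $K_0$-part asserts splitting and cancellation in rank at least $\max(2,d+1)$, where $d=\dim R$; see [G4, §1]. The best previous results I know are these.

* Gubeladze [G4] proved elementary transitivity on unimodular rows for cancellative $M$, and hence surjective $K_1$-stability.
* Sarwar [Sa] proved cancellation for partially cancellative, torsion-free, seminormal monoids.
* Keshari and Mathew [KM] proved splitting in rank at least $\max(2,d+\operatorname{rank}M)$, with better bounds for special monoids.

Garg and Gupta [GG] record splitting and elementary cancellation as open even for submonoids of $\mathbb N^r$. Injective $K_1$-stability for monoid algebras is recorded as open in [Re], and Bhaumik [Bh] asks about surjective $K_2$-stability.

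For $\mathbb Z$-gradings, Rao and Sarwar [RS] treated Rees algebras of domains, Garg and Gupta [GG] graded subalgebras of $R[x^{\pm1}]$, and Banerjee [Ba] positively graded domains. There the grading lowers the classical bound by one. In Theorem A it lowers the bound by essentially the full rank of the grading group.

I do not prove injective stability for $K_2$ or stability for higher $K$-groups.

### Method

We shrink a graded domain birationally, one generator at a time, until it becomes a cone or a polynomial extension. Each step is controlled by a localization at monic polynomials, as in Quillen's induction [Q]. This replaces Gubeladze's pyramidal descent. A birational descent for rows in the top dimension appears in [GG].

The main new tools are Lemma 4.1, Proposition 5.3 and the passage from rows to $K_1$ and $K_2$ in §6. Lemma 5.1 is inspired by Gubeladze's lifting to polynomial rings [G4]. Lemma 4.2 adapts Lindel's rescaling [Li]. The passage from rows to cancellation follows [Li, DK, GG].

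## 2. Standard facts

Write $e=(1,0,\dots,0)$, $(v)$ for the ideal generated by the entries of a row $v$, and $v\sim w$ for equivalence under $E_n$. For an ideal $I\subset A$, let $A\ltimes I=A\oplus I$, with product $(a,x)(b,y)=(ab,ay+bx+xy)$. The ring $\mathbb Z\ltimes I$ is defined in the same way.

**(F1) Excision** [vdK, Theorem 3.21]. Let $n\ge3$. The set of $E_n(A,I)$-orbits of unimodular rows congruent to $e$ modulo $I$ is unchanged if $A$ is replaced by $\mathbb Z\ltimes I$. It is therefore a functor $W(I)=W_n(I)$ from nonunital rings to pointed sets. It commutes with filtered colimits, and
$$W(I)\to W(J)\to W(J/I)$$
is exact for ideals $I\subset J$.

If $J\to J/I$ has a section as a map of nonunital rings, the first map has trivial kernel. Indeed, with $\pi$ the resulting projection, replace $v=e\epsilon$ by $v=e\,\pi(\epsilon)^{-1}\epsilon$. In particular, a row is trivial in $W(I)$ if and only if it is equivalent to $e$ over $A\ltimes I$.

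**(F2) Dilation** [Su, §3]. Let $n\ge3$, $h\in A$, $\epsilon(X)=\prod_{l=1}^Lx_{i_lj_l}(X_l)$ and $a\in A_h^L$. For all large $k$ and all $c\in A^L$, the matrix $\epsilon(a)^{-1}\epsilon(a+h^kc)$ lies in the image of $E_n(A)$. (It is a product of fixed conjugates of the $x_{i_lj_l}(h^kc_l)$, to which Suslin's lemma applies.)

**(F3) Local–global principle** [G2, Corollary 7.4]. Let $A$ be $\mathbb N$-graded and $I\subset A_+$ homogeneous. A class in $W(I)$ is trivial if it becomes trivial at every maximal ideal of $A_0$. (Apply the cited result to $A\ltimes I$.)

**(F4) Stable range** [Bs, Pl, Va, ST]. Call a Noetherian ring *$\delta$-small* if $\dim A/fA\le\delta$ and $\dim A_f\le\delta$ for some $f\in A$. Then $\operatorname{sr}A\le\delta+1$, and every $A\ltimes I$ is $\delta$-small too.

If $N\ge\operatorname{sr}A+1$, then $E_N(A)$ is transitive on unimodular rows. If also $N\ge3$, then $GL_N(A)\cap E(A)=E_N(A)$, and $K_2(N,A)\to K_2(N+1,A)$ is surjective.

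**(F5) Polynomial rings.** Let $\Pi$ be a polynomial ring over $\mathbb Z$, on any set of variables, and let $N\ge3$. Then $SL_N(\Pi)=E_N(\Pi)$ and $W_N(\Pi)$ is trivial [Su]. Also $K_2(\Pi)=K_2(\mathbb Z)$ is generated by $\{-1,-1\}$ [We]. Projective modules over Laurent polynomial rings over a field are free [S1].

**(F6) Dimension.** The localization $R\langle T\rangle$ of $R[T]$ at the monic polynomials has dimension $\dim R$ [La, IV.1]. If $R\subset C$ is a finitely generated extension of domains and $\mathfrak r$ is a prime over $\mathfrak p$, then [Ma, Theorem 15.5]
$$\operatorname{ht}\mathfrak r+\operatorname{trdeg}_{R/\mathfrak p}C/\mathfrak r\le\operatorname{ht}\mathfrak p+\operatorname{trdeg}_RC.$$

**(F7) General position.** Let $C$ be a localization of a Noetherian ring $A$, with $\dim C<n$. Let $g\in A$ be invertible in $C$, and let $v\in A^n$. Then some $w\in v+gA^n$ is unimodular over $C$. (Choose $w_i\in v_i+gA$ outside the minimal primes of $(w_1,\dots,w_{i-1})C$.)

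## 3. Three properties of pairs, and the induction

A *pair* $(A,I)$ is a ring with an ideal. We write $(A,s)$ for $(A,sA)$. A *cover* $(A',I')\to(A,I)$ is a surjective ring homomorphism mapping $I'$ onto $I$. Its *relative kernel* is $\ker(I'\to I)$.

For Noetherian $A$, call $v\in A^n$ *$I$-isolated* if $V(v)\setminus V(I)$ is closed in $\operatorname{Spec}A$. Equivalently, $I^jA_{1+I}\subset(v)A_{1+I}$ for some $j$, which we call an *exponent* of $v$. If $w\equiv v\pmod{I^{j+1}}$, Nakayama's lemma gives $(w)A_{1+I}=(v)A_{1+I}$. Hence:

$(*)$ *Such a $w$ is $I$-isolated with exponent $j$. If also $V(w)\subset V(I)$, then $I^j\subset(w)$.*

We consider three properties of a pair $(A,I)$.

* $\mathbf Z_n$ ($n\ge2$, $A$ Noetherian): for every $I$-isolated $v\in A^n$ and every $k$, there is $w\equiv v\pmod{I^k}$ with $V(w)\subset V(I)$.
* $\mathbf U_n$ ($n\ge3$): $W_n(I)$ is trivial.
* $\mathbf L_n$ ($n\ge4$): for every cover $(A',I')\to(A,I)$ with relative kernel $\mathfrak a$, the map $W_n(\mathfrak a)\to W_n(I')$ has trivial kernel.

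They will give splitting, cancellation, and stability for $K_1$ and $K_2$, respectively.

**Theorem C.** *Let $A$ be a finitely generated graded $R$-algebra with $\delta(A)\le\delta$, and let $I$ be homogeneous. Then $(A,I)$ has $\mathbf Z_n$ for $n\ge\delta+1$, $\mathbf U_n$ for $n\ge\delta+2$, and $\mathbf L_n$ for $n\ge\delta+3$.*

Fix $\delta$, and let $\mathbf X$ be any one of these properties in its stated range.

**Lemma 3.1.** *Let $n\ge\delta+3$. If $A$ is $\delta$-small, or if $I$ is nilpotent, then $(A,I)$ has $\mathbf L_n$.*

*Proof.* Take a cover with relative kernel $\mathfrak a$. Let $\Lambda'\to\Lambda$ be $A'\ltimes I'\to A\ltimes I$ in the first case and $\mathbb Z\ltimes I'\to\mathbb Z\ltimes I$ in the second. In both cases $\operatorname{sr}\Lambda\le n-2$. The kernel $\mathfrak b$ of this map contains $\mathfrak a$, and $\mathfrak b\to\mathfrak b/\mathfrak a$ has a section.

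Let $v$ represent a class of $W(\mathfrak a)$ that dies in $W(I')$. Write $v=e\phi(y')$ with $y'\in\mathrm{St}_n(\Lambda')$. The image $y\in\mathrm{St}_n(\Lambda)$ fixes $e$. By (F4), the lower right block of $\phi(y)$ lies in $E_{n-1}(\Lambda)$, and $K_2(n,\Lambda)$ comes from the indices $2,\dots,n$. So $y$ is a product of generators $x_{ij}$ with $i\ne1$.

Lift that product letter by letter to $y''$. Then $v=e\phi(y''^{-1}y')\in eE_n(\Lambda',\mathfrak b)$. By (F1), $v$ is trivial in $W(\mathfrak a)$. ∎

**Lemma 3.2.** *A pair $(A,I)$ has $\mathbf X$ in each of the following cases.*

1. *$I$ is nilpotent.*
2. *There is an ideal $\mathfrak c$ with $\mathfrak c\cap I=0$ such that $(A/\mathfrak c,I)$ has $\mathbf X$.*
3. *There is an ideal $I_1\subset I$ such that $(A,I_1)$ and $(A/I_1,I/I_1)$ have $\mathbf X$.*

*Proof.* For $\mathbf U_n$, case 1 holds because the first entry of the row is a unit in $A\ltimes I$. The other cases follow from (F1).

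For $\mathbf L_n$, case 1 is Lemma 3.1. In case 2, a cover of $(A,I)$ is a cover of $(A/\mathfrak c,I)$ with the same relative kernel. In case 3, let $I_1'\subset I'$ be the preimage of $I_1$. Both maps $W(\mathfrak a)\to W(I_1')\to W(I')$ have trivial kernel.

For $\mathbf Z_n$, case 1 is vacuous, and case 2 follows from $D(I)\subset V(\mathfrak c)$. In case 3, take $k$ large and use the quotient pair to find $v'\equiv v\pmod{I^k}$ with $V(v')\cap V(I_1)\subset V(I)$. By $(*)$, the set $V(v')\setminus V(I_1)=V(v')\setminus V(I)$ is closed. So there is $w\equiv v'\pmod{I_1^k}$ with $V(w)\subset V(I_1)$. Then $V(w)\subset V(I)$. ∎

Let $\mathfrak q_1,\mathfrak q_2,\dots$ be the minimal primes of $A$, and filter $I$ by the homogeneous ideals $I\cap\mathfrak q_1\cap\dots\cap\mathfrak q_j$. Lemma 3.2 shows that **Theorem C for the domains $A/\mathfrak q_j$ implies it for $A$.**

For a finitely generated graded domain $A$, let $r(A)$ be the rank of the group generated by its degrees. Inverting all nonzero homogeneous elements gives $F(A)[\mathbb Z^{r(A)}]$, so $\operatorname{trdeg}_{R_A}A=t(A)+r(A)$. Put
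$$\nu(A)=\dim R_A+\operatorname{trdeg}_{R_A}A.$$
Say that another such domain $A'$, possibly over another base ring, *precedes* $A$ if $\delta(A')\le\delta$ and $(r(A'),\nu(A'))<(r(A),\nu(A))$ lexicographically.

**Lemma 3.3.** *Let $A\supset R$ be a finitely generated graded domain with $\delta(A)\le\delta$.*

1. *If $\mathfrak q\ne0$ is a homogeneous prime, then $A/\mathfrak q$ precedes $A$.*
2. *Let $m\in A$ be homogeneous, and let $S$ consist of the monic polynomials in $m$ over $R$. Then $S^{-1}A$ is zero, or is a graded domain over $S^{-1}R[m]$ that precedes $A$. Homogeneous elements of $A$ remain homogeneous.*

*Proof.* (1) The rank does not increase, and $\nu$ drops by (F6). Put $\mathfrak p=\mathfrak q\cap R$ and $t'=t(A/\mathfrak q)$. Lift a transcendence basis of $F(A/\mathfrak q)$ to elements $y_1,\dots,y_{t'}\in F(A)\cap A_{\mathfrak q}$. Apply (F6) to $C=R[y_1,\dots,y_{t'}]$ and $\mathfrak r=C\cap\mathfrak qA_{\mathfrak q}$:
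$$\operatorname{ht}\mathfrak r+t'\le\operatorname{ht}\mathfrak p+t(A).$$
If $\mathfrak p=0$, then $t'\le t(A)$, which suffices. Otherwise $\operatorname{ht}\mathfrak r\ge1$, and
$$\delta(A/\mathfrak q)\le\dim R/\mathfrak p+1+t'\le\dim R+t(A)\le\delta.$$

(2) Let $G$ be the group generated by the degrees. If $\deg m\ne0$, then $m$ is transcendental over $R$. Grade $S^{-1}A$ by $G/(G\cap\mathbb Q\deg m)$. The rank drops, while $t$ and the dimension of the base are unchanged.

If $\deg m=0$, keep the grading. If $m$ is transcendental over $R$, the base keeps its dimension and $t$ drops. If $m$ is algebraic, $t$ is unchanged and the base is a proper quotient of $R\langle T\rangle$, so its dimension drops. In both cases $\nu$ drops. ∎

**Proposition 3.4.** *Theorem C for $\mathbf X$ follows from the four statements below. In the last two, $A$ is a finitely generated graded domain with $\delta(A)\le\delta$, and Theorem C for $\mathbf X$ may be assumed for all domains preceding $A$.*

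* **(Dim)** *If $A$ is a Noetherian domain of dimension at most $\delta$, then every $(A,s)$ has $\mathbf X$.*
* **(Desc)** *Let $B\subset A=B[m]$ be Noetherian domains with $B_s=A_s$, where $0\ne s\in B$. Let $S\subset A$ be a multiplicative set of monic polynomials in $m$ over $B$. If $(B,s)$ and $(S^{-1}A,s)$ have $\mathbf X$, so does $(A,s)$.*
* **(Cone)** *If $A$ is $\mathbb N$-graded with $A_0=R$, and $s\ne0$ is homogeneous of positive degree, then $(A,s)$ has $\mathbf X$.*
* **(Poly)** *Let $A=B[x]$, where $B$ is graded by $G'$ and $A$ by $G'\times\mathbb Z$, with $\deg x=(0,1)$. If $0\ne s\in B$ is homogeneous, then $(A,sx)$ has $\mathbf X$.*

*Proof.* We use induction on $(r,\nu)$. Let $A\supset R$ be a domain with group of degrees $G=\mathbb Z^r$, and let $I\neq0$. By Lemmas 3.2(3) and 3.3(1), it suffices to prove $\mathbf X$ for $(A,\sigma)$ for one nonzero homogeneous $\sigma\in I$. If $r=0$, then $\dim A\le\delta$ and (Dim) applies.

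Otherwise let $m_1,\dots,m_q$ be nonzero homogeneous generators of $A$. We construct $\sigma$ and a graded subalgebra $A^0\ni\sigma$ with $A^0_\sigma=A_\sigma$.

*Case $r=1$.* Reverse the grading if necessary, and choose a nonzero homogeneous $\sigma\in I$ of positive degree. For large $k$, the algebra $A^0=R[\sigma,\sigma^km_1,\dots,\sigma^km_q]$ is as in (Cone).

*Case $r\ge2$.* Choose a nonzero homogeneous $s\in I$ divisible by all $m_i$. Then $A_s$ has a homogeneous unit in every degree. Choose a surjection $\rho:G\to\mathbb Z$ with $\rho(\deg s)=0$, and a homogeneous unit $x$ of $A_s$ with $\rho(\deg x)=1$. Multiplying by a power of $s$, assume $x\in A$. For large $k$ put
$$B=R\big[s,\ s^km_ix^{-\rho(\deg m_i)}\ (1\le i\le q)\big]\subset A.$$
Since $B$ lies in $\rho$-degree $0$, the element $x$ is transcendental over $B$. So $A^0=B[x]$ and $\sigma=sx$ are as in (Poly).

The rings $A^i=A^0[m_1,\dots,m_i]$ all have the same $r,\nu,t$ as $A$. Hence $(A^0,\sigma)$ has $\mathbf X$. By (Desc), Lemma 3.3(2) and induction, so does each $(A^i,\sigma)$ in turn. Finally, $A^q=A$. ∎

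## 4. Removing zeros: the property $\mathbf Z_n$

Let $n\ge\delta+1$. For a Noetherian domain $A$ and $s\ne0$, we allow rows $v\in A_s^n$. Such a row is *$s$-isolated* if it is unimodular over $A_{s(1+sA)}$. It is *$s$-approximable* if every set $v+s^kA^n$ contains a row unimodular over $A_s$.

Both notions are invariant under $GL_n(A_s)$. Property $\mathbf Z_n$ for $(A,s)$ says that isolated rows are approximable. So (Dim) follows from (F7).

The first lemma improves the denominator set $1+sA$ to $1+sB$.

**Lemma 4.1.** *Let $B\subset A=B[m]$ be Noetherian domains and $0\ne s\in B$. Let $S$ be a multiplicative set of monic polynomials in $m$ over $B$ such that $(S^{-1}A,s)$ has $\mathbf Z_n$. For every $s$-isolated $v\in A_s^n$ and every $k$, there are $b\in1+s^kB$ and $u\in s^kmA^n$ such that $bv+u$ is unimodular over $A_{s(1+sB)}$.*

*Proof.* Put $B'=B_{1+sB}$. Suppose that $v'$ is $s$-isolated and that $\mathfrak b=(v')A_s\cap A$ contains a polynomial in $m$ with leading coefficient in $1+sB$. Then $(A/\mathfrak b)\otimes_BB'$ is finite over $B'$, and $s$ is invertible in it. By Nakayama's lemma it is zero, so $v'$ is unimodular over $A_{s(1+sB)}$.

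It therefore suffices to produce such a $v'=bv+u$. If $0\in S$, take $v'=v$. Assume $0\notin S$.

Scaling $v$ and increasing $k$, we may assume that $v\in A^n$ has an exponent $j<k$. By hypothesis and $(*)$, there are $h\in S$ and $w,w^*\in A_h^n$ with
$$w\equiv v\pmod{s^{j+k}A_h},\qquad\langle w,w^*\rangle=s^j.$$
Put $\lambda(y)=s^{-j}\langle y,w^*\rangle$. Then $\lambda(w)=1$ and $\lambda(v)=1+s^k\eta$ with $\eta\in A_h$. Choose $L$ with $h^Lw\in A^n$.

Write $h=H(m)$ with $H\in B[T]$ monic. Consider two $B$-submodules of $A_h$:
$$O=\{g(m)/h^i: g\in B[T],\ i\ge0,\ \deg g\le i\deg H\},$$
$$N=(1+s^k\eta)mA+h^LmA\subset\lambda(mA^n).$$
Division with remainder gives $A_h=O+mA$. So $Q=A_h/(O+N)$ is a quotient of $mA/h^LmA$, and is a finite $B$-module.

Since $ma\equiv-s^k\eta ma\pmod N$ for $a\in A$, we have $Q=s^kQ$. Hence some $b\in1+s^kB$ kills $Q$. Write $b\eta=c-\lambda(u_0)$ with $c\in O$ and $u_0\in mA^n$. For $u=s^ku_0$ and $v'=bv+u$ we get
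$$\lambda(v')=b+s^kc.$$
For large $i$, the element $h^i(b+s^kc)$ lies in $(v')A_s$ and is a polynomial in $m$ with leading coefficient in $1+sB$. Also $v'$ is $s$-isolated, by $(*)$. ∎

**Proof of (Desc).** Let $v\in A^n$ be $s$-isolated. The row $bv+u$ of Lemma 4.1 is congruent to $v$ modulo $s^k$. Since $A_s=B_s$, it is $s$-isolated for $B$. So it is approximable for $B$, and hence for $A$. As $k$ is arbitrary, $v$ is approximable. ∎

**Lemma 4.2.** *Let $A$ be an $\mathbb N$-graded domain, $0\ne f\in A_0$, $z$ homogeneous of positive degree, and $y\in e+zA_f^n$. Suppose that $by+u$ is unimodular over $A_{f(1+fA_0)}$, where $b\in1+fA_0$ and $u\in f^lzA^n$. Then some $w\in y+f^lzA^n$ is unimodular over $A_f$.*

*Proof.* If $f$ is a unit, take $w=e$. Otherwise choose $a$ with $y-e\in f^{-a}zA^n$. Multiply $b$ and $u$ by a common element of $1+fA_0$ so that $by+u$ is unimodular over $A_{fb}$ and $b\equiv1\pmod{f^{a+l}}$.

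Let $\tau$ be the ring endomorphism that multiplies $A_i$ by $b^{2i}$. For $c\in zA$ we have $\tau(c)\in b^2zA$ and $\tau(c)-c\in(b-1)zA$. So $w=\tau(y+u/b)$ lies in $y+f^lzA^n$ and is congruent to $e$ modulo $bA_f$. It is unimodular over $A_{fb}$, hence over $A_f$. ∎

**Lemma 4.3.** *Let $v,w\in A^n$ with $n\ge2$, let $c\in(w)$, and let $J$ be an ideal. If $v\equiv w\pmod{c^4J}$, then for every $k$ there is $\theta\in GL_n(A)$ with $v\equiv w\theta\pmod{c^4J^k}$.*

*Proof.* Since $(w\theta)=(w)$, it suffices to treat $k=2$ and iterate. Write $v-w=c^4y$ with the entries of $y$ in $J$, and write $c=\langle w,w^*\rangle$.

Let $E_{ij}$ denote the matrix units. For $i\ne j$, the matrix $w_iE_{jj}-w_jE_{ij}$ annihilates $w$ and has trace $w_i$. So some matrix $Y$ satisfies $wY=0$ and $\operatorname{tr}Y=c$. Put
$$X=c^3(w^*)^{T}y-c^2\langle y,w^*\rangle Y.$$
Then $wX=v-w$, the trace of $X$ is zero, and its entries lie in $c^2J$. Square-zero matrices span $\mathfrak{sl}_n(\mathbb Z)$, so $X=\sum\lambda_iN_i$ with $\lambda_i\in c^2J$ and $N_i^2=0$. Take $\theta=\prod(1+\lambda_iN_i)$, which is congruent to $1+X$ modulo $c^4J^2$. ∎

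**Proof of (Cone) and (Poly).** In (Cone), put $z=\sigma=s$. In (Poly), put $z=x$ and $\sigma=sx$, and let $A_i=Bx^i$. Let $v\in A^n$ be $\sigma$-isolated.

*Step 1. There are $0\ne f\in A_0$ and $\alpha\in GL_n(A_{fz})$ with $v\alpha\in e+zA_f^n$. In (Poly), $f$ can be taken homogeneous in $B$ and divisible by $s$.*

In (Cone), let $A'=A\otimes_R\operatorname{Frac}R$ and $C=A'_{1+zA'}$. Then $\dim A'=t(A)+1\le\delta$. Since $z\in\operatorname{rad}C$, we have $\dim C_z\le n-2$. By (F4), $v\epsilon=e$ for some $\epsilon\in E_n(C_z)$. Approximate the parameters of $\epsilon$ $z$-adically by elements of $A'_z$. This gives $\alpha\in E_n(A'_z)$ such that the entries of $v\alpha-e$ lie in $zC\cap A'_z=zA'$. Now clear denominators from $R$.

In (Poly), let $C=F(B)[\mathbb Z^{r(A)-1}]$ be the localization of $B$ at its nonzero homogeneous elements. Regard $C[x]$ as graded over the base $F(B)[x]$, with $x$ in degree $0$. It has smaller rank than $A$ and $\delta(C[x])=1$, so it precedes $A$.

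Over $C[x]$ the row $v$ is $x$-isolated, say with exponent $j$. By induction there is $w\equiv v\pmod{x^{4j+1}}$ with $x^j\in(w)$. By (F5), $w\beta=e$ for some $\beta\in GL_n(C[x^{\pm1}])$. Choose $l$ so that $x^{l-1}\beta$ has entries in $C[x]$. Lemma 4.3 gives $\theta\in GL_n(C[x])$ with $v\theta^{-1}\equiv w\pmod{x^l}$. Take $\alpha=\theta^{-1}\beta$ and clear denominators.

*Step 2. Reduction to an $f$-isolated row.*

Fix a large $k$. By Lemma 3.3(1) and induction, $(A/fA,\sigma)$ has $\mathbf Z_n$. So some $v'\in v+\sigma^kA^n$ has no zeros on $D(\sigma)\cap V(f)$. As $k$ is large, $v'$ is $\sigma$-isolated and $y=v'\alpha$ lies in $e+zA_f^n$.

Since $D(fz)=D(\sigma)\setminus V(f)$, the zero set of $y$ in $D(f)$ equals that of $v'$ in $D(\sigma)$. Hence $y$ is $f$-isolated.

It suffices to show that $y$ is $fz$-approximable. For then so is $v'$, and a row in $v'+(fz)^kA^n$ that is unimodular over $A_{fz}$ is unimodular over $A_\sigma$ and congruent to $v$ modulo $\sigma^k$.

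*Step 3. For every $l\ge1$, some $w\in y+f^lzA^n$ is unimodular over $A_f$.*

We verify the hypothesis of Lemma 4.2. In (Poly), apply Lemma 4.1 to $B\subset B[x]$ and $f$. Its hypothesis holds by Lemma 3.3(2) and induction.

In (Cone), (F6) gives
$$\dim A_{f(1+fR)}\le(\dim R-1)+(t(A)+1)<n.$$
By (F7), there is $u\in f^lzA^n$ with $y+u$ unimodular over $A_{fz(1+fR)}$. Since $y+u\equiv e\pmod z$, it is unimodular over $A_{f(1+fR)}$. Take $b=1$.

*Step 4. Conclusion.*

Choose $a$ with $f^ay\in A^n$, and let $j$ be an exponent of this $f$-isolated row. Apply Step 3 with $l=4j+1$. By $(*)$, $f^j\in(f^aw)$. Lemma 4.3, with $c=f^j$ and $J=fzA$, shows that $f^ay$ is $fz$-approximable. So $y$ is too. ∎

This proves Theorem C for $\mathbf Z_n$.

## 5. Unimodular rows: the property $\mathbf U_n$

The next three statements need no Noetherian or dimension hypothesis. We use this freedom in §6.

**Lemma 5.1.** *Let a ring $\Lambda$ be finite over a subring $B[h]$. Let $v\in\mathrm{Um}(\Lambda^n)$ with $n\ge3$, and suppose $v\sim e$ over $\Lambda_h$. Then $v\sim v'$ over $\Lambda$, where $\Lambda/v_1'\Lambda$ is finite over $B$.*

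*Proof.* Write $v=e\epsilon(a)$ over $\Lambda_h$, in the notation of (F2). The $(1,1)$ entry of $\epsilon(X)$ is a nonempty sum of distinct squarefree monomials. After substituting $X_l=a_l+T^{2^l}$, these become monic polynomials of distinct degrees. So the entry becomes a monic $\Phi\in\Lambda_h[T]$, say of degree $q$.

By (F2), for every large $k$ we have $v\sim v'$ over $\Lambda$, with $v_1'=\Phi(h^k)$ in $\Lambda_h$.

Write $h^j\Phi=h^jT^q+\sum_{i<q}c_iT^i$ with $c_i\in\Lambda$. Choose a finite $B$-submodule $N$ generating $\Lambda$ over $B[h]$, and put $N_p=\sum_{0\le i\le p}h^iN$. Choose $p$ with $c_iN\subset N_p$ for all $i$, and take $k>p$. For some $j'$,
$$h^{j'}\Big(h^{j+kq}+\sum_{i<q}c_ih^{ki}\Big)\in v_1'\Lambda.$$
With $\mu=j'+j+kq$, this gives $h^\mu N\subset N_{\mu-1}+v_1'\Lambda$. Hence $\Lambda=N_{\mu-1}+v_1'\Lambda$. ∎

**Lemma 5.2.** *Unimodular rows of length at least $2$ that are congruent modulo the Jacobson radical are elementarily equivalent.*

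*Proof.* In length $2$, complete the rows to congruent matrices in $SL_2$. Their quotient has a unit in the corner, so it is elementary. In general, change one entry at a time, applying the length $2$ case modulo all but two of the entries. ∎

**Proposition 5.3.** *Let $B\subset A=B[m]$ be domains, $\mathfrak a$ an ideal of $A$, and $h$ a monic polynomial in $m$ over $B$. Let $n\ge3$, and suppose that $\xi\in W_n(\mathfrak a)$ dies in $W_n(\mathfrak a_h)$.*

1. *If $m$ is an indeterminate and $\mathfrak a\subset mA$ is homogeneous in $m$, then $\xi$ is trivial.*
2. *If $0\ne s\in B$, $B_s=A_s$ and $\mathfrak a\subset sA$, then $\xi$ comes from $W_n(\mathfrak a\cap sB)$.*

*Proof.* Since $W$ commutes with filtered colimits, we may assume $\mathfrak a$ is finitely generated. Replacing $h$ by $mh$, assume $h$ has positive degree. Then $\Lambda=A\ltimes\mathfrak a$ is finite over $B[h]$.

Let $\pi:\Lambda\to A\subset\Lambda$ be the projection. Represent $\xi$ by a row $v$ over $\Lambda$ with $\pi(v)=e$. By Lemma 5.1, $v\sim v'$ with $\Lambda/v_1'\Lambda$ finite over $B$.

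(1) After localization at a maximal ideal of $B$, the ring $\Lambda/v_1'\Lambda$ is semilocal. So $(v_2',\dots,v_n')\sim e$ modulo $v_1'$, and hence $v\sim e$ locally. Apply (F3).

(2) We may assume $s$ is not a unit of $B$. We first show that $v\sim e$ after inverting $1+sB$.

The ideal $v_1'\Lambda$ contains a monic polynomial $g(m)$. Adding $m^Lg(m)$ to $v_2'$ for large $L$, we may assume that the second entry of $u=\pi(v')$ is a monic polynomial in $m$. So $\Lambda/u_2\Lambda$ is also finite over $B$.

Now invert $1+sB$. Since $\mathfrak a^2\subset s\Lambda$, the ideal $\mathfrak a=\ker\pi$ maps into the Jacobson radical of both quotients. Apply Lemma 5.2 first modulo $v_1'$ and then modulo $u_2$:
$$v\sim v'\sim(v_1',u_2,\dots,u_n)\sim u\sim\pi(v)=e.$$
Thus $v=e\epsilon$ with $\epsilon\in E_n(\Lambda_b)$ for some $b\in1+sB$. We may assume $\pi(\epsilon)=1$.

Next we patch. Put $\Gamma=B\ltimes(\mathfrak a\cap sB)\subset\Lambda$. Then $\Gamma_s=\Lambda_s$, so $b$ acts bijectively on $\Lambda/\Gamma$. Hence
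$$\Lambda\cap\Gamma_b=\Gamma,\qquad\Lambda_b=\Gamma_b+b^k\Lambda\quad\text{for all }k.$$
Move the parameters of $\epsilon$ into $\Gamma_b$ by adding elements of $b^k\Lambda$. By (F2), this gives $\epsilon=\epsilon_1\epsilon_2$ with $\epsilon_1\in E_n(\Gamma_b)$ and $\epsilon_2\in E_n(\Lambda)$. Replacing the factors by $\epsilon_1\pi(\epsilon_1)^{-1}$ and $\pi(\epsilon_2)^{-1}\epsilon_2$, assume $\pi(\epsilon_i)=1$.

The row $v\epsilon_2^{-1}=e\epsilon_1$ represents $\xi$, has entries in $\Gamma$, and projects to $e$. It is unimodular over $\Gamma_b$ and over $\Gamma_s$, hence over $\Gamma$. So it defines the required class in $W(\mathfrak a\cap sB)$. ∎

**Proof of Theorem C for $\mathbf U_n$.** Let $n\ge\delta+2$. Statement (Dim) follows from (F4) for $A\ltimes sA$. Statement (Desc) is Proposition 5.3(2) with $\mathfrak a=sA$. Statement (Poly) is Proposition 5.3(1) with $\mathfrak a=sxA$, whose hypothesis holds by Lemma 3.3(2) and induction.

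For (Cone), we use the following observation.

$(\dagger)$ *In (Cone), $A_{\mathfrak p}$ is $\delta$-small for every prime $\mathfrak p$ of $R$.*

If $\mathfrak p=0$, then $\dim A_{\mathfrak p}=t(A)+1\le\delta$. Otherwise take $0\ne f\in\mathfrak p$. By (F6), both $A_{\mathfrak p}/fA_{\mathfrak p}$ and $(A_{\mathfrak p})_f$ have dimension at most $\dim R+t(A)$. This proves $(\dagger)$.

Now (F4) and (F3) give (Cone). ∎

## 6. The property $\mathbf L_n$

Let $n\ge\delta+3\ge4$. We apply the results of §5 to relative kernels of polynomial covers. Below, $Y$ is a set of variables, possibly infinite.

**Lemma 6.1.** *Let $(A^0,I^0)\to(A,I)$ be a cover with relative kernel $\mathfrak a^0$. If $(A^0,I^0)$ has $\mathbf L_n$ and $W(\mathfrak a^0)$ is trivial, then $(A,I)$ has $\mathbf L_n$.*

*Proof.* Take any cover $(A',I')$ with relative kernel $\mathfrak a$. Form $A''=A'\times_AA^0$ and $I''=I'\times_II^0$. This pair covers $(A',I')$ with relative kernel $\mathfrak a^0$, and covers $(A^0,I^0)$ with relative kernel $\mathfrak a$.

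If $\xi\in W(\mathfrak a)$ dies in $W(I')$, its image in $W(I'')$ comes from $W(\mathfrak a^0)$ and is therefore trivial. By $\mathbf L_n$ for $(A^0,I^0)$, the class $\xi$ is trivial. ∎

**Lemma 6.2.** *The pairs $(\mathbb Z[z,Y],z)$ and $(\mathbb Z[z,x,Y],zx)$ have $\mathbf U_n$ and $\mathbf L_n$.*

*Proof.* Property $\mathbf U_n$ follows from §5 by passing to the limit over finite subsets of $Y$. Every cover of the first pair has a section, so that pair has $\mathbf L_n$ by (F1).

Cover the second pair by $(\mathbb Z[w,z,x,Y],w)$, with $w\mapsto zx$. The relative kernel is generated by $w(w-zx)$. Give $z$, $x$ and the variables $Y$ independent degrees, and put $\deg w=\deg z+\deg x$. The relative kernel is then homogeneous, and over $R=\mathbb Z$ we have $\delta(\mathbb Z[w,z,x,Y])=2$.

Since $n\ge4$, §5 shows that $W_n$ of the relative kernel is trivial. Apply Lemma 6.1. ∎

So it suffices to cover a given pair by a pair from Lemma 6.2 and to show that the relative kernel $\mathfrak a$ has trivial $W(\mathfrak a)$. By $\mathbf U_n$, every class of $W(\mathfrak a)$ dies in the covering ideal. Hence it becomes trivial under any localization over which the given pair has $\mathbf L_n$.

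**Proof of Theorem C for $\mathbf L_n$.** Statement (Dim) is Lemma 3.1.

*(Desc).* Choose $c$ with $s^cm\in B$, and a surjection $\tilde B=\mathbb Z[z,a,Y]\to B$ with $z\mapsto s$ and $a\mapsto s^cm$. Put $\tilde m=a/z^c$ and
$$\tilde A=\tilde B[\tilde m]=\mathbb Z[z,\tilde m,Y].$$
Then $\tilde A_z=\tilde B_z$. We obtain covers $(\tilde A,z)\to(A,s)$ and $(\tilde B,z)\to(B,s)$, with relative kernels $\mathfrak a$ and $\mathfrak a\cap z\tilde B$.

Let $\tilde S$ consist of the monic polynomials in $\tilde m$ over $\tilde B$ that map into $S$. It maps onto $S$. By $\mathbf L_n$ for $(S^{-1}A,s)$, every $\xi\in W(\mathfrak a)$ dies in $W(\mathfrak a_h)$ for some $h\in\tilde S$. By Proposition 5.3(2), $\xi$ comes from $W(\mathfrak a\cap z\tilde B)$. That set is trivial, by $\mathbf L_n$ for $(B,s)$.

*(Poly).* Choose a surjection $\tilde B=\mathbb Z[z,Y]\to B$ with $z\mapsto s$. The relative kernel $\mathfrak a$ of $(\tilde B[x],zx)\to(B[x],sx)$ is homogeneous in $x$ and contained in $(x)$. By Lemma 3.3(2) and induction, every class of $W(\mathfrak a)$ dies after inverting a monic polynomial in $x$. Apply Proposition 5.3(1).

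*(Cone).* Choose a cover $(\Pi=\mathbb Z[z,Y],z)\to(A,s)$ sending $z$ to $s$ and each variable to a nonzero homogeneous element. Grade $\Pi$ accordingly. The relative kernel $\mathfrak a\subset\Pi_+$ is homogeneous.

For a maximal ideal $\mathfrak m$ of $\Pi_0$, the ring $A_{\mathfrak m}$ is zero or $\delta$-small, by $(\dagger)$. So $(A_{\mathfrak m},s)$ has $\mathbf L_n$ by Lemma 3.1, and every class of $W(\mathfrak a)$ dies in $W(\mathfrak a_{\mathfrak m})$. Apply (F3). ∎

This completes the proof of Theorem C.

## 7. Proofs of Theorems A and B

Statements (1)–(4) pass to filtered unions. If $A'\subset A$ is a graded subalgebra, each minimal prime of $A'$ is contracted from a minimal prime of $A$, so $\delta(A')\le\delta(A)$. We may therefore assume that $A$, respectively $M$, is finitely generated.

A *term* means a homogeneous element in Theorem A, and an element $rm$ in Theorem B. A *term ideal* is an ideal generated by terms.

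**Lemma 7.1.** *Let $J\subset I$ be term ideals with $I\not\subset\sqrt J$, and let $P$ be projective. There is a term $s\in I\setminus\sqrt J$ such that $(P/JP)_s$ is free and every pair $(A/J,s^k)$, $k\ge1$, has the three properties of Theorem C.*

*Proof.* Choose a maximal multiplicative set $S$ of terms that meets $I$ and misses $J$. Every term outside $S$ is nilpotent in $S^{-1}(A/J)$. Let $C$ be the quotient of this ring by those terms.

In Theorem A, every nonzero homogeneous element of $C$ is a unit. So $C$ is a Laurent polynomial ring over a field.

In Theorem B, $\mathfrak p=R\setminus S$ is prime, and
$$C=\operatorname{Frac}(R/\mathfrak p)[H],$$
where $H$ is the group completion of $M\cap S$. So $C_{\rm red}$ is a finite product of Laurent polynomial rings over finite extensions of $\operatorname{Frac}(R/\mathfrak p)$.

In both cases (F5) shows that $(P/JP)_s$ is free for some $s\in S\cap I$. In Theorem A, the remaining assertion follows from Theorem C, since $\delta(A/J)\le\delta$ by Lemma 3.3(1).

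In Theorem B, grade $C$ by $H$ modulo torsion; then $\delta(C)\le\delta$. Put $\bar A=A/J$ and $\mathfrak c=\ker(\bar A\to C)$. Replace $s$ by a multiple in $S$ so that $s\mathfrak c$ is nilpotent. Then $s^k\bar A\cap\mathfrak c$ is nilpotent. Theorem C applies to $(\bar A/\mathfrak c,s^k)$, because $\bar A/\mathfrak c$ is a finitely generated graded subalgebra of $C$. Lemma 3.2 finishes the proof. ∎

By Noetherian induction and Lemma 3.2(3), the pair $(A,A)$ has the three properties in both settings.

**Proof of (1) and (2).** Put $n=\operatorname{rank}P$, and for (2) take $I=A$. We prove the assertions over $A/J$, for all term ideals $J\subset I$, by Noetherian induction. They are clear if $I\subset\sqrt J$.

Otherwise choose $s$ by Lemma 7.1, and write $A,P$ for the reductions modulo $J$. After replacing $s$ by a power, there are maps
$$\iota:A^n\to P,\qquad g:P\to A^n,\qquad g\iota=s,\quad\iota g=s.$$

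For (1), induction lifts the given element to some $p\in P$ that is unimodular modulo $s$. The zero set of $g(p)$ in $D(s)$ is the whole non-unimodular locus of $p$, so it is closed. By $\mathbf Z_n$, some row $g(p)+s^2u$ has no zeros in $D(s)$. This row equals $g(p+s\iota(u))$. Thus $p+s\iota(u)$ is unimodular on both $D(s)$ and $V(s)$, and is the required lift.

For (2), let $(a,p)$ be unimodular. Transvections lift along quotients, so by induction we may assume $(a,p)\equiv(1,0)\pmod{s^3}$. Then $p=\iota(c)$ with $c\in s^2A^n$, and the row $(a,c)$ is unimodular. By $\mathbf U_{n+1}$, an element of $E_{n+1}(A,s^2A)$ takes it to $e$.

That group lies in the group generated by the $x_{ij}(sA)$ [VS, Lemma 2.7]. By the commutator relations, it lies in the group generated by the $x_{1j}(A)$ and $x_{j1}(sA)$. Since $g\iota=s$, the map $1\oplus\iota$ carries each of these operations to a generator of $E(A\oplus P)$. This proves transitivity. Applying it to all modules $P\oplus A^k$ gives cancellation. ∎

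**Proof of (3) and (4).** Surjectivity in (3) follows from $\mathbf U_n$ for $n\ge\delta+2$.

Let $N\ge\delta+2$, and let $y\in\mathrm{St}_{N+1}(A)$ satisfy $\phi(y)=1\oplus\alpha$. Choose a surjection $\Pi\to A$ from a polynomial ring over $\mathbb Z$, with kernel $\mathfrak a$. Lift $y$ to $\tilde y\in\mathrm{St}_{N+1}(\Pi)$.

By $\mathbf L_{N+1}$, the row $e\phi(\tilde y)$ is trivial in $W(\mathfrak a)$. So we can change the lift to make $e\phi(\tilde y)=e$. Changing it further by elements $x_{i1}(\mathfrak a)$, we get
$$\phi(\tilde y)=1\oplus\tilde\alpha,\qquad\tilde\alpha\in SL_N(\Pi)=E_N(\Pi).$$
Hence $\alpha\in E_N(A)$. As this holds for every $N\ge\delta+2$, injectivity in (3) follows.

Now let $y\in K_2(N+1,A)$, so that $\alpha=1$. Write $\tilde y=\tilde y_1\kappa$, where $\tilde y_1$ involves only the indices $2,\dots,N+1$ and $\kappa\in K_2(N+1,\Pi)$. The image of $\tilde y_1$ comes from $K_2(N,A)$; permuting indices does not affect its stable class, since $K_2(A)$ is central. By (F5), the stable class of $\kappa$ is a power of $\{-1,-1\}$, which comes from $K_2(3,\mathbb Z)$.

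So $K_2(N+1,A)$ and $K_2(N,A)$ have the same image in $K_2(A)$ for every $N\ge\delta+2$. This proves (4). ∎
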